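\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\numberwithin{equation}{section}

\newcommand{\sssec}{\subsubsection}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\bs}{\backslash}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Cohomology of $S$-arithmetic groups over function fields]{Finiteness of the cohomology of $S$-arithmetic groups over function fields}
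\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an $S$-arithmetic subgroup of a connected reductive group over a global function field of characteristic $p$. The group $\Gamma$ need not be finitely generated, and its cohomology groups modulo $p$ can be infinite. In this paper, we show that $p$ is the only source of infinite generation in its homology: every group $H_i(\Gamma,\Z)$ is the direct sum of a finitely generated group and a $p$-group of finite exponent. We also show that $H^*(\Gamma,R)$ is a finitely generated algebra over any commutative noetherian ring $R$ in which $p$ is invertible. There is no restriction on the group, the set of places or the degree.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a global function field of characteristic $p$ and $S$ a finite non-empty set of places of $F$. Let $G$ be a connected reductive group over $F$ and $\Gamma\subset G(F)$ an $S$-arithmetic subgroup, not necessarily a congruence subgroup.

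Over a number field, the analogous groups have classifying spaces with finitely many cells in each dimension (Borel and Serre \cite{BS76}). Their homology groups are therefore finitely generated, and by the method of Quillen \cite{Qu} so are their cohomology rings modulo a prime. The same is true over $F$ when $G$ is anisotropic (Serre \cite{Se71}).

For isotropic groups over $F$ this argument is not available. Suppose that $G$ is isotropic and absolutely almost simple, and let $d$ be the sum of its ranks at the places of $S$. Bux, K\"ohl and Witzel \cite{BKW} proved that $\Gamma$ is of type $F_{d-1}$, so that $H_i(\Gamma,\Z)$ is finitely generated for $i<d$. But $\Gamma$ is not of type $FP_d$ (Bux and Wortman \cite{BW}), and $H^d(\Gamma',\F_p)$ is infinite for a suitable subgroup $\Gamma'$ of finite index (Wortman \cite{Wo}). This leaves the question whether, in degrees $\geq d$, the homology is finitely generated away from $p$.

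\medskip

For coefficients in a field of characteristic zero, finite dimensionality goes back to Harder \cite{Ha77}; this is the result closest to ours. Torsion has been studied for particular groups. For $SL_2$ and $PGL_2$, see Serre \cite{Se80}, Stuhler \cite{St}, Wendt \cite{We} and Alvarado and Bravo \cite{AB}. Soul\'e \cite{So} treated Chevalley groups over a polynomial ring. Quillen treated $GL_n$ with one place in his proof of the finite generation of the $K$-groups of curves \cite{Gr}. The corresponding quotients of Bruhat--Tits buildings are studied in \cite{KY}, \cite{FKS} and \cite{BV} for general linear groups, and in \cite{BL} for Chevalley groups and one place. As far as we know, the question has remained open for general $G$ and $S$.

In this paper we answer it in all cases. We prove the following two theorems.

\begin{thm}\label{thm-integral}
For every $i\geq 0$, the group $H_i(\Gamma,\Z)$ is the direct sum of a finitely generated abelian group and an abelian $p$-group of finite exponent. There are only finitely many primes $\ell$ such that $\bigoplus_i H_i(\Gamma,\Z)$ has an element of order $\ell$.
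\end{thm}

\begin{thm}\label{thm-coeff}
Let $R$ be a commutative noetherian ring in which $p$ is invertible. Let $M$ be an $R\Gamma$-module which is finitely generated over $R$.

(a) The $R$-modules $H_i(\Gamma,M)$ and $H^i(\Gamma,M)$ are finitely generated for all $i$.

(b) The $R$-algebra $H^*(\Gamma,R)$ is finitely generated, and $H^*(\Gamma,M)$ is a finitely generated module over it.
\end{thm}

Wortman's theorem shows that neither the $p$-group in the first statement nor the hypothesis on $p$ in the second can be removed. Together with Quillen's work, the proof also gives the growth rate of the Betti numbers modulo $\ell\neq p$ (Corollary \ref{cor-quillen}).

Both theorems come from a geometric statement, Theorem \ref{thm-contraction}. Suppose that $G$ is semisimple, and let $X$ be the product of its buildings at the places of $S$. For a large class of normal subgroups $N\subset\Gamma$, we deform $N\bs X$ equivariantly into a subset which is compact modulo $\Gamma$. In particular, $\Gamma\bs X$ is dominated by a finite complex. The deformation is obtained by running geodesic flows backwards. This is impossible on $X$, where geodesic rays merge. But far enough in a cusp, two rays which merge are already equal modulo $N$.

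The flows are the counterpart for buildings of the geodesic action of Borel and Serre \cite{BS73}. The collapse of deep horospheres is the mechanism of Harder's theorem on the support of cusp forms \cite{Ha74}. It has geometric versions due to Drinfeld and Gaitsgory \cite{DG} and to Xue (\cite{Xu} Section 4). The technique of lowering the height for one simple root at a time is used in Section 5 of \cite{Xu}.

\subsection*{Structure of the paper}

Section 1 transfers reduction theory to the building and constructs the flows. Section 2 inverts the flows in the cusps and proves the deformation theorem. Section 3 deduces Theorems \ref{thm-integral} and \ref{thm-coeff} and extends them to groups with a split unipotent radical.

\subsection*{Notations and conventions}

\sssec{}
We write $\A=F_S\times\A^S$ for the ad\`eles of $F$, where $F_S=\prod_{v\in S}F_v$. For a linear algebraic group $H$ over $F$ we put $H_S=H(F_S)$. The components of $g\in H(\A)$ are denoted by $g_S$ and $g^S$, and are also viewed as elements of $H(\A)$.

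\sssec{}
A subgroup of $H(F)$ is $S$-arithmetic if it is commensurable with $H(F)\cap K^S$ for a compact open subgroup $K^S\subset H(\A^S)$. It is then discrete in $H_S$. Its conjugates under $H(F)$ are $S$-arithmetic, and so are its intersections with closed $F$-subgroups.

\sssec{}
For $t\in\R$ we put $t_+=\max(t,0)$. We use the Hochschild--Serre spectral sequence and the spectral sequence of a group acting on a complex as in \cite{Br} Chapter VII.

\section{Reduction theory on the building}

In Sections 1 and 2, the group $G$ is connected and semisimple. In this section we attach to every minimal parabolic $F$-subgroup some flows and height functions on the building. Their properties are collected in Lemma \ref{lem-flow} and Proposition \ref{prop-heights}.

\subsection{Reminder of adelic reduction theory}

\sssec{}
Let $A$ be a maximal $F$-split torus of $G$, let $L_0$ be its centralizer, and let $P_0=L_0U_0$ be a minimal parabolic $F$-subgroup. Let $\Delta$ be the set of simple relative roots. It is a basis of the dual of
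$$\fa:=X_*(A)\otimes\R=\Hom(X_F^*(P_0),\R).$$
For $I\subset\Delta$, let $P_I=L_IU_I$ be the standard parabolic subgroup whose Levi subgroup has simple roots $\Delta\smallsetminus I$. Thus $P_\Delta=P_0$, and the groups $P_\alpha:=P_{\{\alpha\}}$ are the maximal proper ones.

\sssec{}
Choose an integer $e\geq1$ and cocharacters $\lambda_\alpha$ of $A$ with $\langle\beta,\lambda_\alpha\rangle=e\,\delta_{\alpha\beta}$ for $\alpha,\beta\in\Delta$. Choose $z\in F_S^\times$ with $|z_v|_v>1$ for all $v\in S$. Put
$$a_\alpha=\lambda_\alpha(z),\qquad a_I=\prod_{\alpha\in I}a_\alpha .$$
The element $a_I$ is central in $L_{I,S}$. Since $P_I$ is the parabolic subgroup attached to the cocharacter $\sum_{\alpha\in I}\lambda_\alpha$, we have
\begin{equation}\label{eq-contract}
a_I^{-n}ua_I^n\longrightarrow 1\quad(n\to+\infty),
\end{equation}
uniformly for $u$ in a compact subset of $U_{I,S}$.

\sssec{}
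Logarithms are taken to the base $\prod_{v\in S}|z_v|_v^{e}$. Define $\hgt:P_0(\A)\to\fa$ by $\langle\chi,\hgt(b)\rangle=\log|\chi(b)|$ for $\chi\in X^*_F(P_0)$. Then
$$\beta(\hgt(a_\alpha))=\delta_{\alpha\beta}.$$
The image of $\hgt$ is a lattice, because absolute values of id\`eles are integral powers of $p$. Its kernel $P_0(\A)^1$ contains $P_0(F)$.

Choose a compact open subgroup $K=\prod_vK_v=K_S\times K^S$ with $G(\A)=P_0(\A)K$. We extend $\hgt$ to $G(\A)$ by $\hgt(bk)=\hgt(b)$.

\begin{thm}[\cite{Ha69} Sections 2.2 and 2.3; see also \cite{Sp}]\label{thm-reduction}
\

(a) There exists $c\in\R$ such that for every $g\in G(\A)$, some $\gamma\in G(F)$ satisfies $\beta(\hgt(\gamma g))\geq c$ for all $\beta\in\Delta$.

(b) For every $c\in\R$ there exists $c'\in\R$ with the following property. Suppose that $g\in G(\A)$ and $\gamma\in G(F)$ satisfy $\beta(\hgt(g))\geq c$ and $\beta(\hgt(\gamma g))\geq c$ for all $\beta\in\Delta$. If $\alpha\in\Delta$ and $\alpha(\hgt(g))\geq c'$, then $\gamma\in P_\alpha(F)$.

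(c) The quotients $P_0(F)\bs P_0(\A)^1$ and $U_\alpha(F)\bs U_\alpha(\A)$ are compact.
\end{thm}

\sssec{}\label{sss-cocompact}
Put $P^1_{0,S}=P_{0,S}\cap P_0(\A)^1$. For a compact open subgroup $K'\subset P_0(\A^S)$, the group $P^1_{0,S}\times K'$ is open in $P_0(\A)^1$. Its orbits on $P_0(F)\bs P_0(\A)^1$ are open, hence closed, hence compact. So $P_0(F)\cap K'$ is cocompact in $P^1_{0,S}$, and the same follows for every $S$-arithmetic subgroup of $P_0$. In the same way, $S$-arithmetic subgroups of $U_\alpha$ are cocompact in $U_{\alpha,S}$.

\subsection{Reminder of Bruhat--Tits buildings}

The facts in this subsection are standard. See \cite{Ti} Sections 2 and 3, \cite{BT1} Sections 7.3, 7.4 and 7.6, and \cite{BT2} Section 4.2.

\sssec{}
Let $X$ be the product of the buildings of the groups $G(F_v)$, $v\in S$. It is a locally finite polysimplicial complex of finite dimension, with a complete CAT(0) metric. In particular it is contractible. The group $G_S$ acts on $X$ by cellular isometries, with compact open stabilizers. We fix a compact set $C_0$ with $G_S C_0=X$.

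\sssec{}
For each $v\in S$ choose a maximal $F_v$-split torus containing $A$. Let $\Sigma\subset X$ be the product of their apartments. It is a subcomplex isometric to a Euclidean space, and $A_S$ acts on it by translations. The Iwasawa decomposition gives $X=P_{0,S}\,\Sigma$. Therefore every closed cell lies in $b\Sigma$ for some $b\in P_{0,S}$.

\sssec{}\label{sss-levi}
The subset $L_{0,S}\,\Sigma$ is a copy of the enlarged building of $L_{0,S}$. This building has a Euclidean factor on which $L_{0,S}$ acts by translations, given by the valuations of its characters. We project onto this factor, restrict to the $F$-rational characters, and take a weighted sum over $v\in S$. The result is a Lipschitz map $h_0:L_{0,S}\,\Sigma\to\fa$, affine on $\Sigma$, such that
$$h_0(mx)=\hgt(m)+h_0(x)\qquad(m\in L_{0,S}).$$

\subsection{Geodesic flows}

From here to the end of Section 1 we assume that $\Delta\neq\emptyset$.

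\sssec{}
Let $I\subset\Delta$ be non-empty. The element $a_I$ translates $\Sigma$ by a vector $w_I$, which is non-zero by \ref{sss-levi}. Let $\xi_I\in\partial X$ be the common endpoint of the rays $x+\R_{\geq0}w_I$, $x\in\Sigma$. For $x\in X$ and $t\geq0$, let $\psi^I_t(x)$ be the point at distance $t\|w_I\|$ from $x$ on the ray from $x$ to $\xi_I$.

We have $\psi^I_{t+t'}=\psi^I_t\psi^I_{t'}$, and $\psi_t^I$ commutes with every isometry fixing $\xi_I$. Each $\psi^I_t$ is $1$-Lipschitz, since the distance between two asymptotic rays is a bounded convex function (\cite{BH} II.2 and II.8).

\begin{lem}\label{lem-flow}
(a) The group $P_{I,S}$ fixes $\xi_I$. Thus $\psi^I_t(bx)=b(x+tw_I)$ for $b\in P_{I,S}$ and $x\in\Sigma$.

(b) Let $\Omega\subset U_{I,S}$ and $C\subset X$ be compact. For all large enough $t$, every element of $\Omega$ fixes $\psi^I_t(C)$ pointwise.

(c) For $x\in X$, the orbit $U_{I,S}\,x$ meets $L_{I,S}\,\Sigma$ in exactly one point $\pi_I(x)$. The map $\pi_I$ is $1$-Lipschitz.

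(d) If $\psi^I_t(x)=\psi^I_t(x')$ for some $t\geq 0$, then $x'\in U_{I,S}\,x$.
\end{lem}

\begin{proof}
We omit the index $I$.

(a) For $b\in P_S$, the sequence $(a^{-n}ba^n)_{n\geq0}$ is bounded by (\ref{eq-contract}). So for $x\in\Sigma$ the distance between $ba^nx$ and $a^nx$ is bounded. Hence $b\xi=\xi$.

(b) The set $C$ is covered by finitely many closed cells. We may therefore assume that $C=bC'$, with $b\in P_{0,S}$ and $C'\subset\Sigma$ compact. The pointwise stabilizer of $C'$ is open. By (\ref{eq-contract}), it contains $a^{-n}b^{-1}\Omega ba^n$ for some $n\geq0$. Then $\Omega$ fixes $ba^nC'=\psi_n(C)$ pointwise. By (a), it fixes $\psi_t(C)$ pointwise for all $t\geq n$.

(c) and (d). Every $U_S$-orbit meets $L_S\Sigma$, because $X=P_S\Sigma$. Write $x=uy$ and $x'=u'y'$, with $u,u'\in U_S$ and $y,y'\in L_S\Sigma$. On $L_S\Sigma$ we have $\psi_n=a^n$ for integers $n\geq0$. By (a) and (b), for large $n$ we have $\psi_n(x)=a^ny$ and $\psi_n(x')=a^ny'$. Taking also $n\geq t$, we get
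$$\operatorname{dist}(y,y')=\operatorname{dist}(\psi_nx,\psi_nx')\leq\operatorname{dist}(\psi_tx,\psi_tx').$$
The case $t=0$ gives (c), and the general case gives (d).
\end{proof}

\sssec{}
Define $h=h_0\circ\pi_\Delta:X\to\fa$. It is Lipschitz, and
\begin{equation}\label{eq-h}
h(bx)=\hgt(b)+h(x),\qquad h(\psi^\alpha_tx)=h(x)+t\hgt(a_\alpha)
\end{equation}
for $b\in P_{0,S}$ and $\alpha\in\Delta$. The first formula follows from \ref{sss-levi}. The second holds on $\Sigma$, where $h$ is affine and $\psi_1^\alpha=a_\alpha$. It extends to $X$ by the first formula and Lemma \ref{lem-flow} (a).

\subsection{Heights attached to rational parabolic subgroups}

\sssec{}
Let $\cB$ be the set of minimal parabolic $F$-subgroups. Every $B\in\cB$ is of the form $\gamma^{-1}P_0\gamma$, for a unique class $\gamma\in P_0(F)\bs G(F)$. We put
$$P_\alpha(B)=\gamma^{-1}P_\alpha\gamma,\qquad U_\alpha(B)=\gamma^{-1}U_\alpha\gamma,\qquad\psi_t^{B,\alpha}=\gamma^{-1}\psi^\alpha_t\gamma .$$
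By Lemma \ref{lem-flow} (a), the flow $\psi^{B,\alpha}$ commutes with $P_\alpha(B)_S$ and depends only on $P_\alpha(B)$.

We call the sets $\gamma^{-1}b\Sigma$, $b\in P_{0,S}$, the $B$-apartments. Every closed cell lies in a $B$-apartment. On a $B$-apartment all the maps $\psi_t^{B,\alpha}$ are translations. In particular they commute and are invertible there.

\sssec{}
The subgroup $\Gamma_K=\Gamma\cap K^S$ has finite index in $\Gamma$. For $\gamma\in G(F)$ put
$$\eta(\gamma)=\frac1{[\Gamma:\Gamma_K]}\sum_{\delta\in\Gamma/\Gamma_K}\hgt\big((\gamma\delta)^S\big).$$
This function is right $\Gamma$-invariant. For $B=\gamma^{-1}P_0\gamma$ and $\alpha\in\Delta$, define
$$h_B^\alpha(x)=\alpha\big(h(\gamma x)+\eta(\gamma)\big)+c_0,\qquad \fS_B=\{x\in X\mid h_B^\beta(x)>0\text{ for all }\beta\in\Delta\}.$$
The constant $c_0$ is chosen below. Replacing $\gamma$ by $b\gamma$ with $b\in P_0(F)$ adds $\hgt(b_S)+\hgt(b^S)=0$ to $h(\gamma x)+\eta(\gamma)$. So $h_B^\alpha$ is well defined.

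\begin{prop}\label{prop-heights}
There are constants $c_0$ and $c_1\geq0$ such that the following properties hold.

(a) The functions $h_B^\alpha$ have a common Lipschitz constant. For $\delta\in\Gamma$ we have $h^\alpha_{\delta B\delta^{-1}}(\delta x)=h^\alpha_B(x)$.

(b) We have $h_B^\beta(\psi_t^{B,\alpha}x)=h_B^\beta(x)+t\,\delta_{\alpha\beta}$.

(c) For every $x\in X$ there exists $B$ such that $h_B^\beta(x)\geq2$ for all $\beta\in\Delta$.

(d) If $x\in\fS_B\cap\fS_{B'}$ and $h_B^\alpha(x)>c_1$, then $P_\alpha(B)=P_\alpha(B')$.

(e) The group $\Gamma$ has finitely many orbits on $\cB$. For $B\in\cB$ and $c\geq0$, the set
$$Z_B(c)=\{x\in X\mid 0\leq h_B^\beta(x)\leq c\text{ for all }\beta\in\Delta\}$$
is contained in $(\Gamma\cap B(F))\,C$ for some compact set $C$.
\end{prop}

\begin{proof}
Parts (a) and (b) follow from the definitions and (\ref{eq-h}).

For (c) and (d), we claim that
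\begin{equation}\label{eq-compare}
h(\gamma x)+\eta(\gamma)-\hgt(\gamma g)
\end{equation}
is bounded, uniformly in $\gamma\in G(F)$, $g\in G_S$ and $x\in gC_0$. Indeed, for $g_1,g_2\in G(\A)$ the difference $\hgt(g_1g_2)-\hgt(g_1)$ lies in the finite set $\hgt(Kg_2)$. So $\eta(\gamma)-\hgt(\gamma^S)$ is bounded. Writing $\gamma_Sg=bk$ with $b\in P_{0,S}$ and $k\in K_S$, we see that $h(\gamma x)-\hgt(\gamma_Sg)$ lies in the compact set $h(K_SC_0)$. Since $\hgt(\gamma g)=\hgt(\gamma_Sg)+\hgt(\gamma^S)$, the claim follows.

Now Theorem \ref{thm-reduction} (a) gives (c) for $c_0$ large enough. Fix such a $c_0$. If $B$ and $B'$ correspond to $\gamma$ and $\gamma'$, we apply Theorem \ref{thm-reduction} (b) to $\gamma g$ and $\gamma'\gamma^{-1}$. This gives (d) for $c_1$ large enough.

We prove (e). The group $\hgt(P_{0,S})$ has finite index in the lattice $\hgt(P_0(\A))$, as it contains a basis of $\fa$. By Theorem \ref{thm-reduction} (c), the group $P_0(\A^S)$ is then the product of $P_0(F)$ and a compact set. So $P_0(F)\bs G(\A^S)/K^S$ is finite. The set $P_0(F)\bs G(F)/(G(F)\cap K^S)$ injects into it. This proves the first assertion.

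Finally, $X=P_{0,S}K_SC_0$ and $\hgt$ has discrete image. By (\ref{eq-h}), the inverse image under $h$ of a bounded set is therefore contained in $P^1_{0,S}C'$ with $C'$ compact. This applies to $\gamma Z_B(c)$. We conclude by \ref{sss-cocompact}, applied to $\gamma\Gamma\gamma^{-1}\cap P_0(F)$.
\end{proof}

\section{Contraction of the cusps}

This section is devoted to Theorem \ref{thm-contraction} below.

\begin{defi}
A normal subgroup $N\subset\Gamma$ is called \emph{full} if $N\cap U(F)$ has finite index in $\Gamma\cap U(F)$ whenever $U$ is the unipotent radical of a maximal proper parabolic $F$-subgroup.
\end{defi}

Normal subgroups of finite index are full. We allow subgroups of infinite index in order to treat arbitrary coefficients in Section 3.

\begin{thm}\label{thm-contraction}
Let $N\subset\Gamma$ be full. There exist a $\Gamma$-stable subcomplex $X'\subset X$ with $\Gamma\bs X'$ compact, and a $\Gamma$-equivariant homotopy from the identity of $N\bs X$ to a map with image in $N\bs X'$.
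\end{thm}

\subsection{Strategy of the proof}

\sssec{}
If $\Delta=\emptyset$, then $\Gamma\bs X$ is compact by \ref{sss-cocompact}, and we take $X'=X$. So we assume that $\Delta\neq\emptyset$. For $\alpha\in\Delta$ and $s\geq0$, consider the $\Gamma$-stable open set
$$X_\alpha(s)=\bigcup_{B\in\cB}\{x\in\fS_B\mid h_B^\alpha(x)>s\}.$$

For large $s$ the flows $\psi^{B,\alpha}$ glue to a flow on $X_\alpha(s)$. We first show that this flow is invertible modulo $N$. Running it backwards lowers the heights of index $\alpha$ and does not change the others. We then do this for each simple root in turn.

\subsection{Deep horospheres}

\begin{lem}\label{lem-horosphere}
For every integer $m\geq1$ there exists $c(m)\geq c_1$ with the following property. Let $B\in\cB$, $\alpha\in\Delta$ and $U=U_\alpha(B)$. If $x\in\fS_B$ and $h_B^\alpha(x)>c(m)$, then
$$U_S\,x=(N\cap U(F))\,x\qquad\text{and}\qquad|\Gamma_x|>m .$$
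\end{lem}

\begin{proof}
Since $N$ is normal, the statement is unchanged when $(B,x)$ is moved by an element of $\Gamma$. By Proposition \ref{prop-heights} (e), it is enough to find a constant for fixed $B$ and $\alpha$.

By \ref{sss-cocompact} and the fullness of $N$, the group $N\cap U(F)$ is cocompact in $U_S$. In particular it is infinite. Choose a compact set $\Omega\subset U_S$ which contains more than $m$ elements of $\Gamma$ and satisfies $U_S=(N\cap U(F))\,\Omega$. Choose a compact set $C$ with $Z_B(0)\subset(\Gamma\cap B(F))\,C$. By Lemma \ref{lem-flow} (b), there exists $t_0$ such that $\Omega$ fixes $\psi^{B,\alpha}_t(C)$ pointwise for $t\geq t_0$.

Let $x\in\fS_B$. Put $t_\beta=h_B^\beta(x)>0$, and suppose that $t_\alpha\geq t_0$. In a $B$-apartment containing $x$ there is a point $y$ such that
$$x=\Big(\prod_{\beta\neq\alpha}\psi^{B,\beta}_{t_\beta}\Big)\psi^{B,\alpha}_{t_\alpha}(y).$$
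We have $y\in Z_B(0)$ by Proposition \ref{prop-heights} (b). After moving $x$ and $y$ by an element of $\Gamma\cap B(F)$, we may assume that $y\in C$. Then $\Omega$ fixes $\psi^{B,\alpha}_{t_\alpha}(y)$. As $\Omega\subset B_S$ commutes with all the flows $\psi^{B,\beta}$, it fixes $x$. Both assertions follow.
\end{proof}

\subsection{Inverting the flow}

\sssec{}
From now on we put $s=c(1)$. Fix $\alpha\in\Delta$ and let $x\in X_\alpha(s)$. By Proposition \ref{prop-heights} (d), the group $P_\alpha(B)$ is the same for all $B$ such that $x\in\fS_B$. So we can define
$$\varphi_t(x)=\psi^{B,\alpha}_t(x)\qquad(t\geq0)$$
using any such $B$. For \emph{every} $B$ with $x\in\fS_B$ we then have
\begin{equation}\label{eq-phi}
h_B^\beta(\varphi_tx)=h_B^\beta(x)+t\,\delta_{\alpha\beta}.
\end{equation}
Thus $\varphi_t$ is a $\Gamma$-equivariant map from $X_\alpha(s)$ to $X_\alpha(s+t)$.

\begin{prop}\label{prop-inverse}
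The map $\varphi_t$ induces a bijection
$$N\bs X_\alpha(s)\longrightarrow N\bs X_\alpha(s+t).$$
Denote its inverse by $\varphi_{-t}$. Then $(t,Nx)\mapsto\varphi_{-t}(Nx)$ is continuous on the open subset of $\R_{\geq0}\times(N\bs X)$ defined by $x\in X_\alpha(s+t)$.
\end{prop}

\begin{proof}
(1) Surjectivity. Let $x\in\fS_B$ with $h_B^\alpha(x)>s+t$. In a $B$-apartment containing $x$, take the point $y$ with $\psi_t^{B,\alpha}(y)=x$. Then $y\in\fS_B$ and $h_B^\alpha(y)>s$, so $\varphi_t(y)=x$.

(2) Injectivity. By equivariance, it is enough to show that two points $y,y'\in X_\alpha(s)$ with the same image $x$ under $\varphi_t$ lie in one $N$-orbit. Choose $B$ with $y\in\fS_B$ and $h_B^\alpha(y)>s$, and choose $B'$ with $y'\in\fS_{B'}$. By (\ref{eq-phi}), we have $x\in\fS_B\cap\fS_{B'}$ and $h_B^\alpha(x)>c_1$. Hence $P_\alpha(B)=P_\alpha(B')$, and so $\psi_t^{B,\alpha}(y)=\psi_t^{B,\alpha}(y')$. Lemma \ref{lem-flow} (d) gives $y'\in U_\alpha(B)_S\,y$. This orbit is contained in $Ny$ by Lemma \ref{lem-horosphere}.

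(3) Continuity. The projection $X\to N\bs X$ is open, so it is enough to prove continuity as a function of $(t,x)$. Let $x_0\in\fS_B$ with $h_B^\alpha(x_0)>s+t_0$. The same conditions hold for $(t,x)$ near $(t_0,x_0)$. A neighbourhood of $x_0$ is covered by finitely many closed cells, and each of them lies in a $B$-apartment. On each cell, the construction in (1) gives a continuous lift to $X$ of the map $(t,x)\mapsto\varphi_{-t}(Nx)$. A map which is continuous on each member of a finite closed covering is continuous.
\end{proof}

\subsection{Proof of Theorem \ref{thm-contraction}}

\sssec{}
Fix $\alpha\in\Delta$. The time during which a point will flow backwards is
$$\tau(x)=\sup_{B\in\cB}\ \rho_B(x)\,\big(h_B^\alpha(x)-s-1\big)_+,$$
where
$$\rho_B(x)=\min\Big(1,\big(\min_{\beta\in\Delta}h_B^\beta(x)-1\big)_+\Big).$$

\begin{lem}\label{lem-tau}
The function $\tau$ is finite, continuous and $\Gamma$-invariant. The set $V$ of points $x$ such that $x\in X_\alpha(s+\tau(x))$ is open and contains the closure of $\{\tau>0\}$.
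\end{lem}

\begin{proof}
Invariance follows from Proposition \ref{prop-heights} (a). Let $W$ be a ball in $X$. It meets finitely many cells, so there exists $m$ with $|\Gamma_x|\leq m$ for all $x\in W$. By Lemma \ref{lem-horosphere}, we have $h_B^\alpha\leq c(m)$ on $W\cap\fS_B$ for every $B$. As $\rho_B$ vanishes outside $\fS_B$, the term of index $B$ in the supremum agrees on $W$ with
$$\rho_B\cdot\min\big(c(m),(h_B^\alpha-s-1)_+\big).$$
These functions are bounded and Lipschitz, uniformly in $B$. So $\tau$ is finite and continuous. It follows that $V$ is open.

If $\tau(x)>0$, there exists $B$ with $\rho_B(x)>0$ and $h_B^\alpha(x)-s-1>\tau(x)-1$. Hence $x\in V$.

Suppose now that $\tau(x)=0$ and that $x$ is a limit of points $x'$ with $\tau(x')>0$. For each such $x'$ there exists $B$ with $h_B^\beta(x')>1$ for all $\beta$ and $h_B^\alpha(x')>s+1$. If $x'$ is close enough to $x$, the common Lipschitz bound gives $x\in\fS_B$ and $h_B^\alpha(x)>s$. Hence $x\in V$.
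\end{proof}

\sssec{}
For $\theta\in[0,1]$, define $r_{\alpha,\theta}:N\bs X\to N\bs X$ by
$$r_{\alpha,\theta}(Nx)=\begin{cases}\varphi_{-\theta\tau(x)}(Nx)&\text{if }x\in V,\\ Nx&\text{if }x\notin\overline{\{\tau>0\}}.\end{cases}$$
The two open sets cover $X$, and the formulas agree on their intersection. By Proposition \ref{prop-inverse}, this is a $\Gamma$-equivariant homotopy from the identity to $r_\alpha:=r_{\alpha,1}$.

For $\beta\in\Delta$, define the $\Gamma$-stable set
$$Y_\beta=\bigcup_{B\in\cB}\{x\in X\mid\rho_B(x)=1,\ h_B^\beta(x)>s+1\}.$$

\begin{lem}\label{lem-step}
Suppose that $r_\alpha(Nx)=Ny$. Then $y\notin Y_\alpha$. Moreover, for every $\beta\in\Delta$, if $x\notin Y_\beta$ then $y\notin Y_\beta$.
\end{lem}

\begin{proof}
Put $t=\tau(x)$. If $t=0$, then $Ny=Nx$. In this case $x\notin Y_\alpha$, because $\tau>0$ on $Y_\alpha$.

Suppose that $t>0$. We may choose $y\in X_\alpha(s)$ in its $N$-orbit so that $\varphi_t(y)=x$. Assume that $y\in Y_\beta$, and take $B$ with $\rho_B(y)=1$ and $h_B^\beta(y)>s+1$. Formula (\ref{eq-phi}) applies to $y$ and this $B$. It gives $\rho_B(x)=1$ and $x\in Y_\beta$. If $\beta=\alpha$, it also gives
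$$\tau(x)\geq h_B^\alpha(x)-s-1=h_B^\alpha(y)+t-s-1>t,$$
which is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm-contraction}]
Let $r$ be the composition of the maps $r_\alpha$, $\alpha\in\Delta$, in any order. It is equivariantly homotopic to the identity.

Let $Ny$ be in the image of $r$. By Lemma \ref{lem-step}, the point $y$ lies in none of the sets $Y_\beta$. By Proposition \ref{prop-heights} (c), there exists $B$ with $\rho_B(y)=1$. Therefore $y\in Z_B(s+1)$. By Proposition \ref{prop-heights} (a) and (e), the union of the sets $Z_B(s+1)$ is contained in $\Gamma C$ for a finite subcomplex $C$. We take $X'=\Gamma C$.
\end{proof}

\section{Finiteness of the homology and of the cohomology}

In this section we prove Theorems \ref{thm-integral} and \ref{thm-coeff}. Section 3.1 contains some algebraic preparations. Section 3.2 treats small enough subgroups of semisimple groups, and Section 3.3 the general case.

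Throughout, $R$ is a commutative noetherian ring in which $p$ is invertible.

\subsection{Preliminaries on $p$-groups}

\begin{lem}\label{lem-burnside}
Let $M$ be a finitely generated $R$-module. Every subgroup $E\subset\Aut_R(M)$ whose exponent is a power of $p$ is finite.
\end{lem}

\begin{proof}
Let $p^k$ be the exponent. Suppose that $g\in E$ acts trivially on $M_{\mathfrak p}/\mathfrak pM_{\mathfrak p}$, where $\mathfrak p$ is a prime ideal of $R$. The idempotent $\epsilon=1-p^{-k}\sum_{j=0}^{p^k-1}g^j$ then satisfies $\epsilon M_{\mathfrak p}=\mathfrak p\,\epsilon M_{\mathfrak p}$. By Nakayama's lemma $\epsilon M_{\mathfrak p}=0$, so $g$ acts trivially on $M_{\mathfrak p}$.

The module $M$ embeds in the product of its localizations at its finitely many associated primes. Hence $E$ embeds in the product of the groups $GL(M_{\mathfrak p}/\mathfrak pM_{\mathfrak p})$ for these primes. By Burnside's theorem (\cite{La} Section 9), a linear group whose exponent is finite and invertible in the ground field is finite.
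\end{proof}

\begin{lem}\label{lem-exponent}
For $n,j\geq1$ there is a power of $p$ which kills $H_j(E,\Z)$ for every group $E$ of upper unitriangular $n\times n$ matrices over $F$.
\end{lem}

\begin{proof}
Such a group has a normal series of length at most $n$ whose quotients are elementary abelian $p$-groups. We show by induction on $k$ that $H_j(E,\Z)$ is killed by some $p^{f(k,j)}$ whenever $E$ has such a series of length $k$.

For $k=1$, the K\"unneth formula and passage to the inductive limit show that we can take $f(1,j)=1$. In general, let $E'$ be the first term of the series below $E$. The term $H_a(E/E',H_b(E',\Z))$ of the Hochschild--Serre spectral sequence is killed by $p^{f(k-1,b)}$ if $b>0$, and by $p$ if $b=0$ and $a>0$. So we can take $f(k,j)=1+\sum_{b=1}^jf(k-1,b)$.
\end{proof}

\sssec{}\label{sss-class}
Let $\cC$ be the class of abelian groups $D$ such that $p^nD$ is finitely generated for some $n\geq 0$. It is stable under subgroups and quotients. It is also stable under extensions. Indeed, suppose that $p^mD'$ and $p^n(D/D')$ are finitely generated. Then $p^nD\subset D_1+D'$ with $D_1$ finitely generated, so $p^{n+m}D\subset D_1+p^mD'$.

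Every $D\in\cC$ is the direct sum of a finitely generated group and a $p$-group of finite exponent. To see this, let $T$ be its torsion subgroup. The group $D/T\simeq p^n(D/T)$ is free of finite rank, so $T$ is a direct summand of $D$. The prime-to-$p$ part of $T$ is finite, and its $p$-part has finite exponent.

\sssec{}\label{sss-small}
We call an $S$-arithmetic group \emph{small} if all its finite subgroups are $p$-groups. Every $S$-arithmetic group $\Gamma$ has a small normal subgroup of finite index. Indeed, for a place $v\notin S$, the closure of $\Gamma$ in $G(F_v)$ is compact and has an open normal pro-$p$ subgroup.

\subsection{Small subgroups of semisimple groups}

In this subsection $G$ is semisimple. We replace $X$ by its barycentric subdivision, so that the stabilizer of a simplex fixes it pointwise. We denote by $C_*(X)$ its chain complex.

\begin{lem}\label{lem-chains}
Let $\Lambda$ be a commutative noetherian ring, and let $M$ be a $\Lambda\Gamma$-module which is finitely generated over $\Lambda$. Suppose that a full subgroup $N\subset\Gamma$ acts trivially on $M$. Then the complexes $C_*(X)\otimes_\Gamma M$ and $\Hom_\Gamma(C_*(X),M)$ have finitely generated homology over $\Lambda$.
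\end{lem}

\begin{proof}
The space $N\bs X$ is a $\Gamma/N$-CW complex, with chain complex $C_*(X)_N$. We apply equivariant cellular approximation (\cite{tD} II.2) to the map and to the homotopy of Theorem \ref{thm-contraction}. It shows that the identity of $C_*(X)_N$ is $\Gamma$-equivariantly chain homotopic to a map which factors through $C_*(X')_N$.

The two complexes of the lemma depend only on $C_*(X)_N$. Their homology is therefore a direct summand of the homology of the same complexes formed with $X'$. The terms of the latter are finite direct sums of modules $M_{\Gamma_\sigma}$ or $M^{\Gamma_\sigma}$, where $\sigma$ is a simplex of $X'$. These modules are finitely generated.
\end{proof}

\begin{prop}\label{prop-small}
Suppose that $\Gamma$ is small.

(a) Let $M$ be an $R\Gamma$-module which is finitely generated over $R$. Then $H_i(\Gamma,M)$ and $H^i(\Gamma,M)$ are finitely generated over $R$, and vanish for $i>\dim X$.

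(b) We have $H_i(\Gamma,\Z)\in\cC$ for all $i$.
\end{prop}

\begin{proof}
The stabilizers $\Gamma_\sigma$ are discrete and compact, so they are finite $p$-groups.

(a) Since $X$ is contractible and $p$ is invertible in $R$, the complex $C_*(X)\otimes R$ is a projective resolution of $R$ over $R\Gamma$. So the complexes of Lemma \ref{lem-chains} compute the homology and the cohomology of $\Gamma$. Let $N$ be the kernel of $\Gamma\to\Aut_R(M)$. For a unipotent $F$-subgroup $U$, the exponent of $U(F)$ is a power of $p$. By Lemma \ref{lem-burnside}, the image of $\Gamma\cap U(F)$ in $\Aut_R(M)$ is finite. Thus $N$ is full, and Lemma \ref{lem-chains} applies.

(b) Consider the spectral sequence
$$E^1_{a,b}=\bigoplus_{\sigma}H_b(\Gamma_\sigma,\Z)\Longrightarrow H_{a+b}(\Gamma,\Z),$$
where $\sigma$ runs over the $a$-simplices of $X$ modulo $\Gamma$. The row $b=0$ is the complex $C_*(X)\otimes_\Gamma\Z$. By Lemma \ref{lem-chains} with $\Lambda=\Z$ and $N=\Gamma$, the groups $E^2_{a,0}$ are finitely generated.

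Choose an embedding $G\subset GL_n$. A finite $p$-subgroup of $GL_n(F)$ is conjugate to a group of upper unitriangular matrices. By Lemma \ref{lem-exponent}, for $b>0$ the group $E^1_{a,b}$ is killed by a power of $p$. Hence all the groups $E^2_{a,b}$ lie in $\cC$, and so does each $H_i(\Gamma,\Z)$.
\end{proof}

\subsection{Reductive groups}

Now let $G$ be any connected reductive group.

\begin{lem}\label{lem-reductive}
There exist a normal subgroup $\Gamma'\subset\Gamma$ of finite index and an integer $n_0$ such that $\Gamma'$ satisfies the conclusions of Proposition \ref{prop-small}, with $n_0$ in place of $\dim X$.
\end{lem}

\begin{proof}
Let $T=G/G^{\mathrm{der}}$. The image of $\Gamma$ in $T(F)$ is bounded at every place outside $S$. Over a finite extension which splits $T$, it therefore embeds in a finite product of groups of $S$-units. By Dirichlet's theorem it is finitely generated.

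Using \ref{sss-small}, we choose a small normal subgroup $\Gamma'$ of finite index whose image in $T(F)$ is torsion free. We get an exact sequence
$$1\to\Gamma''\to\Gamma'\to\Z^k\to1,$$
where $\Gamma''$ is a small $S$-arithmetic subgroup of $G^{\mathrm{der}}$. The homology and cohomology groups of $\Z^k$ with values in a module $D$ are subquotients of finite direct sums of copies of $D$, and vanish in degrees $>k$. We conclude by Proposition \ref{prop-small} for $\Gamma''$ and the Hochschild--Serre spectral sequences.
\end{proof}

We fix such a subgroup $\Gamma'$ and put $Q=\Gamma/\Gamma'$. Since $Q$ is finite, each group $H_a(Q,D)$ or $H^a(Q,D)$ is a subquotient of a finite direct sum of copies of $D$.

\begin{proof}[Proof of Theorem \ref{thm-integral}]
The groups $H_a(Q,H_b(\Gamma',\Z))$ lie in $\cC$. Hence $H_i(\Gamma,\Z)\in\cC$, and the first assertion follows from \ref{sss-class}.

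By Lemma \ref{lem-reductive}, the whole sum $\bigoplus_iH_i(\Gamma',\Z[1/p])$ is finitely generated over $\Z[1/p]$. So it has $\ell$-torsion for only finitely many primes $\ell$. If $\ell$ does not divide $p|Q|$, the transfer embeds the $\ell$-torsion of $H_i(\Gamma,\Z)$ in $H_i(\Gamma',\Z[1/p])$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-coeff}]
Part (a) follows from Lemma \ref{lem-reductive} and the Hochschild--Serre spectral sequences.

For (b) we use the theorem of Evens \cite{Ev}: the $R$-algebra $H^*(Q,R)$ is finitely generated, and $H^*(Q,D)$ is a noetherian module over it for every $RQ$-module $D$ which is finitely generated over $R$. The spectral sequence
$$E_2^{a,b}=H^a(Q,H^b(\Gamma',M))\Longrightarrow H^{a+b}(\Gamma,M)$$
is a spectral sequence of $H^*(Q,R)$-modules. By Lemma \ref{lem-reductive} it has finitely many non-zero rows, and each row is noetherian. The rows of $E_\infty$ are the graded pieces of a finite filtration of $H^*(\Gamma,M)$ by $H^*(Q,R)$-submodules. So $H^*(\Gamma,M)$ is a finitely generated module over $H^*(Q,R)$, which acts through the inflation map to $H^*(\Gamma,R)$. Applying this to $M$ and to $R$ gives (b).
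\end{proof}

\subsection{Complements}

\begin{cor}\label{cor-quillen}
Suppose that $G$ is semisimple, and let $\ell\neq p$ be a prime. The series $\sum_i\dim H^i(\Gamma,\F_\ell)\,t^i$ is a rational function. The order of its pole at $t=1$ is the largest rank of an elementary abelian $\ell$-subgroup of $\Gamma$.
\end{cor}

\begin{proof}
Rationality follows from Theorem \ref{thm-coeff} (b). Let $\Gamma'$ be a small normal subgroup of finite index, $Q=\Gamma/\Gamma'$ and $Y=\Gamma'\bs X$. The stabilizer $\Gamma_\sigma$ of a simplex surjects onto the stabilizer in $Q$ of its image, and the kernel is a $p$-group. Comparing the spectral sequences of the two actions, we get $H^*(\Gamma,\F_\ell)\simeq H^*_Q(Y,\F_\ell)$.

The complex $Y$ has finite dimension, and $H^*(Y,\F_\ell)$ is finite by Lemma \ref{lem-chains}. Under these hypotheses, the order of the pole is the largest rank of an elementary abelian $\ell$-subgroup of $Q$ with a fixed point on $Y$ (\cite{Qu} Theorem 7.7). Such a subgroup lifts to some $\Gamma_\sigma$, by Sylow's theorem. Conversely, every finite $\ell$-subgroup of $\Gamma$ fixes a point of the CAT(0) space $X$ and injects into $Q$.
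\end{proof}

\begin{cor}
Theorems \ref{thm-integral} and \ref{thm-coeff} hold for every linear algebraic group $G$ over $F$ which is an extension of a connected reductive group $\overline G$ by an $F$-split unipotent group $U$. In particular they hold for the parabolic $F$-subgroups of a connected reductive group.
\end{cor}

\begin{proof}
The $U$-torsor $G\to\overline G$ is trivial, since $\overline G$ is affine and $U$ is split. So $G(F)\to\overline G(F)$ is surjective, and the image $\overline K$ of a compact open subgroup $K'\subset G(\A^S)$ is compact open. As $U(F)$ is dense in $U(\A^S)$, the group $G(F)\cap K'$ surjects onto $\overline G(F)\cap\overline K$. Hence the image $\overline\Gamma$ of $\Gamma$ in $\overline G(F)$ is $S$-arithmetic.

Let $E=\Gamma\cap U(F)$. For $j>0$ the group $H_j(E,\Z)$ is killed by a power of $p$, by Lemma \ref{lem-exponent}. So Theorem \ref{thm-integral} for $\Gamma$ follows from the theorem for $\overline\Gamma$ and the Hochschild--Serre spectral sequence.

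By Lemma \ref{lem-burnside}, the kernel $E'$ of the action of $E$ on $M$ has finite index, which is a power of $p$. By Lemma \ref{lem-exponent} and the universal coefficient theorem, $E'$ has no higher homology or cohomology with values in $M$. The same is then true for $E$. Therefore $H_*(\Gamma,M)=H_*(\overline\Gamma,M_E)$ and $H^*(\Gamma,M)=H^*(\overline\Gamma,M^E)$, compatibly with cup products. So Theorem \ref{thm-coeff} for $\Gamma$ follows from the theorem for $\overline\Gamma$.
\end{proof}

\end{document}
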